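\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\cl}[1]{{\mathcal #1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Divisors in Residue Classes and Small Roots of Congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that, for every $\alpha>0$, an integer $n$ has $O_\alpha(1)$ divisors
in any reduced residue class to a modulus exceeding $n^\alpha$.  This answers
a question of Lenstra, who treated $\alpha>1/4$.  We also show that a monic
congruence of degree $d$ to a square-free modulus $N$ has $O_{d,\ep}(1)$ roots
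in any interval of length $N^{1-\ep}$, where the classical range is
$N^{1/d-\ep}$.  Both results come from a single estimate, with optimal
exponent, for integers having prescribed residues.  The proof applies Vojta's
height inequality, which we quote from a recent preprint of OpenAI, to cyclic
products of determinants.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Let $N$ be a positive integer, and suppose that for each prime $p\mid N$ we
are given a non-empty set $R_p$ of at most $\ell$ integers.  The extent to
which an integer $x$ agrees with these lists of residues is measured by the
divisor
\[
G(x)=\prod_{p^e\|N}\,\max_{r\in R_p}\,\gcd(x-r,p^e)
\]
of $N$.  Our subject is the counting function
\[
M(I,Y)=\#\{x\in I\cap\Z:\, G(x)\ge Y\},
\]
where $I$ is an interval of length $X\ge1$.  We ask when $M(I,Y)$ has a bound
which is independent of $N$ and of the residues.

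Any divisor $q\ge Y$ of $N$ yields a whole residue class modulo $q$ on which
$G(x)\ge Y$.  Thus there can be no such bound in general if $Y$ is much
smaller than $X$.  If $Y>X$ then $x$ is determined by $G(x)$ together with a
choice of one element from each $R_p$, so that $M(I,Y)\ll_{\ell,\ep}N^{\ep}$.
The difficulty is to replace $N^\ep$ by a constant.

The classical approach, which goes back to Gallagher's larger
sieve~\cite{Gal}, compares the size of the product of all the differences
$x_i-x_j$ with its divisibility by the primes in $N$.  Writing $X=N^\xi$ and
$Y=N^\beta$, one finds that $M(I,Y)\ll_{\ell,\ep}1$ when
\begin{equation}\label{johnson}
\xi\le\frac{\beta^2}{\ell}-\ep .
\end{equation}

This condition appears in three well known problems.  The first concerns the
divisors of an integer $n$ in a reduced residue class to a modulus
$s>n^\alpha$.  Lenstra~\cite{Len} proved that there are $O_\alpha(1)$ of these
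when $\alpha>1/4$, and asked whether the same holds for every $\alpha>0$.
Coppersmith, Howgrave-Graham and Nagaraj~\cite{CHN} obtained the bound
$O((\alpha-1/4)^{-3/2})$ in the same range.  Divisors of size $n^\beta$
correspond to $\ell=1$ and $\xi=\beta-\alpha$ in~(\ref{johnson}), and $1/4$
arises as the maximum of $\beta-\beta^2$.

The second concerns the roots modulo $N$ of a monic polynomial $f$ of degree
$d$.  The work of Konyagin and Steger~\cite{KS} and of Coppersmith~\cite{Cop}
shows that there are $O_{d,\ep}(1)$ roots in an interval of length
$N^{1/d-\ep}$.  For the weaker condition $\gcd(f(x),N)\ge N^\beta$ one can
handle the length $N^{\beta^2/d-\ep}$, see Howgrave-Graham~\cite{HG} and
May~\cite{May}.  The congruence $x^d\equiv0\pmod{p^d}$ shows that the exponent
$1/d$ cannot be increased without some restriction on repeated roots.  Moreover
Chinburg, Hemenway, Heninger and Scherr~\cite{CHHS} proved that auxiliary
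polynomials of the kind used by Coppersmith do not exist beyond this exponent.

The third is the list decoding of Chinese remainder codes, studied by
Goldreich, Ron and Sudan~\cite{GRS}, Boneh~\cite{Bon}, and Guruswami, Sahai and
Sudan~\cite{GSS}.  Here $\xi$ is the rate of the code, (\ref{johnson}) is the
Johnson bound, and $\xi=\beta$ corresponds to capacity.

A different source of uniform bounds is Vojta's conjecture with truncated
counting function~\cite[Conjecture~2.3]{Voj}.  A proof of this, with an
accompanying formalization in Lean, was released by
OpenAI~\cite[Theorem~A]{OAI} in December 2026.  We need only the case of
rational points over $\Q$, which is as follows.

\begin{prop}[\cite{OAI}]\label{vojta}
Let $W$ be a smooth projective geometrically integral variety over $\Q$, let
$D$ be a reduced divisor on $W$ with simple normal crossings, and let $A$ be a
big line bundle.  Fix height functions $h_{K_W+D}$ and $h_A$, and a projective
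model of $W$ over $\Z$.  For $P\in(W\setminus D)(\Q)$ let $N^{(1)}(P)$ be the
sum of $\log p$ over the primes at which $P$ reduces into the closure of $D$.
Then for any $\eta>0$ there are a proper closed subset $Z\subset W$ containing
$D$, and a constant $c$, such that
\[
h_{K_W+D}(P)\le N^{(1)}(P)+\eta\, h_A(P)+c
\]
for every $P\in(W\setminus Z)(\Q)$.
\end{prop}

Radomskii~\cite{Rad} has used the case in which $W$ is a product of lines to
prove the conjecture of Cilleruelo and Granville on lattice points in short
arcs, and that of Ruzsa on divisors in short intervals.  This is the closest
earlier work.  We shall apply Proposition~\ref{vojta} to the space of
configurations of points on a line, and so replace~(\ref{johnson}) by the
condition $\xi\le\beta-\ep$, whatever the value of $\ell$.

\begin{theorem}\label{one}
For any positive integer $\ell$ and any $\ep>0$ there is a constant
$C(\ell,\ep)$ such that
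\[
M(I,XN^\ep)\le C(\ell,\ep)
\]
for every modulus $N$, every choice of sets $R_p$ with $\#R_p\le\ell$, and every
interval $I$ of length $X\ge1$.
\end{theorem}

In particular, every Chinese remainder code has lists of bounded size at any
fixed distance from capacity, both for list decoding and for list recovery.

For a monic polynomial $f$ we may take $R_p$ to consist of the roots of $f$
modulo $p$, with $R_p=\{0\}$ if there are none.  If $p$ does not divide the
discriminant we lift these roots to roots modulo $p^e$ by Hensel's lemma.
Under the hypothesis below we then have $G(x)\ge\gcd(f(x),N)$, which gives the
following.

\begin{corollary}\label{cor}
Let $f\in\Z[x]$ be monic of degree $d\ge1$, and suppose that no prime whose
square divides $N$ divides the discriminant of $f$.  If $0<\ep\le\beta\le1$
then any interval of length $N^{\beta-\ep}$ contains at most $C(d,\ep)$
integers $x$ for which
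\[
\gcd(f(x),N)\ge N^\beta.
\]
In particular the congruence $f(x)\equiv0\pmod N$ has at most $C(d,\ep)$
solutions in any interval of length $N^{1-\ep}$.
\end{corollary}

Next we answer Lenstra's question.

\begin{theorem}\label{two}
For any $\alpha>0$ there is a constant $c(\alpha)$ with the following property.
If $n,r,s$ are positive integers with $s>n^\alpha$ and $\gcd(r,s)=1$, then $n$
has at most $c(\alpha)$ positive divisors congruent to $r$ modulo $s$.
\end{theorem}

Taken by itself, this is the non-archimedean counterpart of
\cite[Theorem~1.2]{Rad}, and it could also be obtained by adapting the proof
given there.  That proof works with ratios of divisors of a single integer.
No such ratios are available in Theorem~\ref{one}, where the residues are
arbitrary and may be selected independently at each prime.

Finally, we can remove all conditions on the congruence, provided that we
compare the number of roots in an interval with its average value.

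\begin{theorem}\label{three}
Let $f\in\Z[x]$ have degree $d\ge1$, and let $\rho$ be the number of its roots
modulo $N$.  Then for any interval $I$ of length $X$ and any $\ep>0$ we have
\[
\#\{x\in I\cap\Z:\, f(x)\equiv0\ ({\rm mod}\ N)\}
\ll_{d,\ep}1+N^\ep\,\frac{\rho X}{N}.
\]
\end{theorem}

All of these upper bounds depend on Proposition~\ref{vojta}, which is at
present available only as a preprint, and which we use without reproving it.
We give no explicit value for $C(\ell,\ep)$, and no algorithm for finding the
integers counted.  The appendix shows that $C(\ell,\ep)$ and $c(\alpha)$ must
grow at least exponentially with $1/\ep$ and $1/\alpha$.

The idea of gaining uniformity by applying a Diophantine inequality to many
solutions at once is familiar from the work of Caporaso, Harris and
Mazur~\cite{CHM} and of McKinnon~\cite{McK}.  Looper~\cite{Loo} has applied
consequences of Vojta's conjecture to the differences of points which cluster
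$p$-adically, in a dynamical setting.

\section{Cyclic Products of Determinants}

It is convenient to work homogeneously.  For $v,w\in\Z^2$ we write $[v,w]$ for
the determinant with columns $v$ and $w$.  We shall say that a set
$\cl{V}\subset\Z^2$ of primitive vectors is \emph{$X$-bounded} if
\[
1\le\bigl|[v,w]\bigr|\le X
\]
for all distinct $v,w\in\cl{V}$.  For example, the vectors $(x,1)$ with
$x\in I\cap\Z$ form an $X$-bounded set.

Let $m\ge4$, and let $v_1,\ldots,v_m$ be distinct members of such a set.  To
each permutation $\gamma$ of $\{1,\ldots,m\}$ we attach the non-zero integer
\[
\Delta_\gamma=[v_{\gamma(1)},v_{\gamma(2)}]\,[v_{\gamma(2)},v_{\gamma(3)}]
\cdots[v_{\gamma(m)},v_{\gamma(1)}],
\]
and we set
\[
\Lambda=\Lambda(v_1,\ldots,v_m)=\lcm_\gamma|\Delta_\gamma|.
\]
The argument behind~(\ref{johnson}) uses the same product of differences at
every prime, and many of its factors contribute nothing at a given prime.  In
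estimating $\Lambda$ we are free to choose a different cyclic order for each
prime, so that congruent vectors are placed next to one another.

The price for this is that there is no useful elementary upper bound for
$\Lambda$, although each $\Delta_\gamma$ has modulus at most $X^m$.  The
following lemma supplies one, after the removal of the radical $\rad(\Lambda)$,
that is to say, of the product of the distinct primes dividing $\Lambda$.

\begin{lemma}\label{global}
For each $m\ge4$ there are constants $E_m$ and $c_m$ with the following
property.  Any $X$-bounded set with more than $E_m$ elements contains distinct
vectors $v_1,\ldots,v_m$ for which
\[
\frac{\Lambda}{\rad(\Lambda)}\le c_mX^{m+1}.
\]
\end{lemma}

This is the only point at which Proposition~\ref{vojta} is used.  The proof is
postponed to~\S\ref{globalproof}.

\section{The $p$-adic Estimate}

Suppose now that for each prime $p\mid N$ we have a non-empty set $\cl{R}_p$ of
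at most $\ell$ vectors in $\Z^2\setminus p\Z^2$, and put
\[
G(v)=\prod_{p^e\|N}\,\max_{r\in\cl{R}_p}\,\gcd([v,r],p^e).
\]
When $\cl{R}_p=\{(r,1):r\in R_p\}$ and $v=(x,1)$ this is the function $G(x)$ of
the introduction.

\begin{lemma}\label{local}
Let $v_1,\ldots,v_m$ be distinct members of an $X$-bounded set.  If $p^e\|N$
then
\[
\ord_p\Lambda\ge\sum_{i=1}^m\ord_pG(v_i)-\ell e.
\]
\end{lemma}

\begin{proof}
Write $a_i=\ord_pG(v_i)$, so that $0\le a_i\le e$.  For each $i$ choose
$r_i\in\cl{R}_p$ with $p^{a_i}\mid[v_i,r_i]$.  We divide the indices into at
most $\ell$ groups according to the value of $r_i$.

Suppose that $r_i=r_j=r$ and that $a_i\ge a_j$.  In the identity
\[
[v_i,v_j]\,r=[v_i,r]\,v_j-[v_j,r]\,v_i
\]
the right-hand side is divisible by $p^{a_j}$.  Since $r\notin p\Z^2$ it follows
that $p^{a_j}\mid[v_i,v_j]$.

We choose $\gamma$ so that the members of each group are consecutive, and are
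arranged in non-increasing order of $a_i$.  Each index $j$ which is not the
first in its group then contributes a factor $p^{a_j}$ to $\Delta_\gamma$,
through the determinant formed with its predecessor.  The remaining indices
number at most $\ell$, and each has $a_j\le e$.  Since
$\Delta_\gamma\mid\Lambda$ this proves the lemma.
\end{proof}

We can now prove a homogeneous form of Theorem~\ref{one}.

\begin{prop}\label{homog}
Let $\cl{V}$ be an $X$-bounded set, where $X\ge1$, and suppose that
$G(v)\ge XN^\ep$ for every $v\in\cl{V}$.  Then $\#\cl{V}\le C(\ell,\ep)$, for a
constant depending only on $\ell$ and $\ep$.
\end{prop}

\begin{proof}
We may assume that $\ep\le1$.  Take $m=\lceil(\ell+3)/\ep\rceil$, so that
$m\ge4$.  If $\#\cl{V}\le E_m$ there is nothing to prove.  Otherwise let
$v_1,\ldots,v_m$ be the vectors provided by Lemma~\ref{global}.

For $p^e\|N$ Lemma~\ref{local} gives
\[
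\ord_p\frac{\Lambda}{\rad(\Lambda)}\ge\ord_p\Lambda-1
\ge\sum_{i=1}^m\ord_pG(v_i)-(\ell+1)e.
\]
As $\Lambda/\rad(\Lambda)$ is an integer we may ignore the other primes, whence
\[
c_mX^{m+1}\ge\frac{\Lambda}{\rad(\Lambda)}
\ge N^{-\ell-1}\prod_{i=1}^mG(v_i)\ge X^mN^{m\ep-\ell-1}\ge X^mN^2.
\]
However $X\le G(v_1)\le N$.  We deduce that $N\le c_m$, and hence that
$X\le c_m$.

Since $[v_1,v_2]\ne0$, a vector $v\in\cl{V}$ is determined by the two integers
$[v,v_1]$ and $[v,v_2]$, each of modulus at most $X$.  Thus
$\#\cl{V}\le(2c_m+1)^2$, and we may take
\[
C(\ell,\ep)=\max\{E_m,(2c_m+1)^2\}.\qedhere
\]
\end{proof}

Theorem~\ref{one} follows on taking $\cl{V}$ to be the set of vectors $(x,1)$
for which $x$ is counted by $M(I,XN^\ep)$.

\section{Divisors and Polynomial Congruences}

\begin{proof}[Proof of Theorem~\ref{two}]
Let $n_0$ be the largest divisor of $n$ coprime to $s$.  Any divisor $x$ of $n$
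with $x\equiv r\pmod s$ is coprime to $s$, and therefore divides $n_0$.  We take
$N=n_0s$, with $R_p=\{0\}$ for $p\mid n_0$ and $R_p=\{r\}$ for $p\mid s$.  For
each of our divisors we then have
\[
G(x)=\gcd(x,n_0)\gcd(x-r,s)=xs.
\]
Since $n<s^{1/\alpha}$ we have $N\le s^{1+1/\alpha}$.  Thus $N^\ep\le s^{1/2}$
for $\ep=\alpha/(2+2\alpha)$.

Each divisor $x$ satisfies $s^{j/2}\le x<s^{(j+1)/2}$ for some integer $j$ with
$0\le j\le2/\alpha$.  For a given $j$ these divisors lie in an interval of
length $X=s^{(j+1)/2}$, and have
\[
G(x)\ge s^{1+j/2}=Xs^{1/2}\ge XN^\ep.
\]
Theorem~\ref{one} now gives the result, with
\[
c(\alpha)=\Bigl(1+\frac2\alpha\Bigr)\,
C\Bigl(1,\frac{\alpha}{2+2\alpha}\Bigr).\qedhere
\]
\end{proof}

For Theorem~\ref{three} we need a standard description of the roots to a prime
power modulus.  We include the short proof.

\begin{lemma}\label{discs}
If $f\in\Z[x]$ has degree $d\ge1$, the solutions of $f(x)\equiv0\pmod{p^e}$ form
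a union of at most $d$ residue classes, each to a modulus dividing $p^e$.
\end{lemma}

\begin{proof}
Let $\theta_1,\ldots,\theta_d$ be the roots of $f$ in $\overline{\Q}_p$.  Let
$\Sigma_i$ be the set of solutions $x\in\Z_p$ such that
$|x-\theta_i|_p\le|x-\theta_j|_p$ for all $j$.  These sets are compact, and
every solution lies in one of them.  If $\Sigma_i$ is non-empty we choose
$x_i\in\Sigma_i$ so that $\delta_i=|x_i-\theta_i|_p$ is maximal, and we put
\[
B_i=\{y\in\Z_p:\,|y-x_i|_p\le\max(\delta_i,p^{-e})\}.
\]
This is a residue class to a modulus dividing $p^e$, and it contains
$\Sigma_i$ by the ultrametric inequality.

It remains to check that each $y\in B_i$ is a solution.  This is clear if
$|y-x_i|_p\le p^{-e}$.  Otherwise
$|y-x_i|_p\le\delta_i\le|x_i-\theta_j|_p$ for every $j$.  Hence
$|y-\theta_j|_p\le|x_i-\theta_j|_p$ for every $j$, and so
$|f(y)|_p\le|f(x_i)|_p\le p^{-e}$.
\end{proof}

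\begin{proof}[Proof of Theorem~\ref{three}]
We may suppose that $\rho\ge1$.  For each $p^e\|N$ let $R_p$ contain one
integer from each of the classes in Lemma~\ref{discs}, so that $\#R_p\le d$.

Let $x$ be a root of $f$ modulo $N$.  For each $p$ we select one of these
classes which contains $x$, and we let $q$ be the product of their moduli.  Then
$q\mid G(x)$, and every integer congruent to $x$ modulo $q$ is a root modulo
$N$.  It follows that $N/q\le\rho$, whence $G(x)\ge N/\rho$.

Put $X_0=N^{1-\ep}/\rho$.  If $X_0\ge1$ then Theorem~\ref{one} shows that an
interval of length $X_0$ contains at most $C(d,\ep)$ roots.  Thus $I$ contains
at most $C(d,\ep)(1+X/X_0)$ roots, as required.  If $X_0<1$ the trivial bound
$1+X\le1+X/X_0$ is sufficient.
\end{proof}

\section{Proof of Lemma~\ref{global}}\label{globalproof}

We begin by making Proposition~\ref{vojta} explicit for configurations of
points on the affine line.  Let $k\ge2$, put $z_0=0$, and let $U$ be the open
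set of points $\mathbf{z}=(z_1,\ldots,z_k)$ in $\mathbb{A}^k$ for which
$z_0,\ldots,z_k$ are distinct.  For each permutation $\sigma$ of
$\{0,\ldots,k\}$ we write
\[
L_\sigma(\mathbf{z})=\prod_{i=1}^k\bigl(z_{\sigma(i)}-z_{\sigma(i-1)}\bigr).
\]
For $\mathbf{z}\in U(\Q)$ let $S(\mathbf{z})$ be the set of primes at which some
difference $z_i-z_j$ with $i\ne j$ is not a unit, and let $h(\mathbf{z})$ be
the logarithmic height of $[1,z_1,\ldots,z_k]$.  Sums over $\nu$ run over all
places of $\Q$, with the usual absolute values.

\begin{lemma}\label{paths}
For any $k\ge2$ and $\eta>0$ there are a non-zero polynomial
$\Phi\in\Q[z_1,\ldots,z_k]$ and a constant $c$ such that
\begin{equation}\label{pathineq}
\sum_\nu\log\max_\sigma|L_\sigma(\mathbf{z})|_\nu^{-1}
\le\sum_{p\in S(\mathbf{z})}\log p+\eta\,h(\mathbf{z})+c
\end{equation}
for every $\mathbf{z}\in U(\Q)$ with $\Phi(\mathbf{z})\ne0$.
\end{lemma}

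This has the shape of the Subspace Theorem, except that the set of places is
allowed to vary with the point.  The differential forms in the proof are affine
versions of the familiar cell forms on the moduli space of points on a line,
for which see Brown, Carr and Schneps~\cite{BCS}.

\begin{proof}
By Hironaka's theorem~\cite{Hir} there are a smooth projective variety $W$ and
a birational morphism $\pi\colon W\to\Proj^k$, defined over $\Q$, such that
$\pi$ is an isomorphism over $U$ and $D=W\setminus U$ is a divisor with simple
normal crossings.  We apply Proposition~\ref{vojta} with the big line bundle
$A=\pi^*\cl{O}(1)$, for which $h_A(\mathbf{z})=h(\mathbf{z})+O(1)$.  We choose
$\Phi\ne0$ so as to vanish on $Z\cap U$.  It remains to bound
$h_{K_W+D}$ from below and $N^{(1)}$ from above.

The $k$ linear forms $z_{\sigma(i)}-z_{\sigma(i-1)}$ generate the same
$\Z$-module as $z_1,\ldots,z_k$.  Hence
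\[
\omega_\sigma:=\bigwedge_{i=1}^k
\frac{d(z_{\sigma(i)}-z_{\sigma(i-1)})}{z_{\sigma(i)}-z_{\sigma(i-1)}}
=\pm\frac{dz_1\wedge\cdots\wedge dz_k}{L_\sigma}.
\]
If $g$ is an invertible function on $U$ then, locally on $W$, it is a unit
times a product of integral powers of equations for the components of $D$.  Thus
$dg/g$ is a global section of $\Omega^1_W(\log D)$.  It follows that each
$\omega_\sigma$ is a global section of $\cl{O}(K_W+D)$.  These sections have no
zeros on $U$.

Choose an adelic metric on $\cl{O}(K_W+D)$.  Since $W$ is projective there are
constants $b_\nu$, all but finitely many of which are $1$, such that
$\|\omega_\sigma\|_\nu\le b_\nu$ on $W(\Q_\nu)$ for every $\sigma$.  Writing
$\iota$ for the identity permutation, we therefore have
\[
\max_\sigma\left|\frac{L_\iota(\mathbf{z})}{L_\sigma(\mathbf{z})}\right|_\nu
=\max_\sigma\frac{\|\omega_\sigma(\mathbf{z})\|_\nu}
{\|\omega_\iota(\mathbf{z})\|_\nu}
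\le\frac{b_\nu}{\|\omega_\iota(\mathbf{z})\|_\nu}
\]
for $\mathbf{z}\in U(\Q)$.  We take logarithms and sum over $\nu$, using the
product formula for $L_\iota(\mathbf{z})$.  This yields
\begin{equation}\label{lowerh}
\sum_\nu\log\max_\sigma|L_\sigma(\mathbf{z})|_\nu^{-1}
\le h_{K_W+D}(\mathbf{z})+O(1).
\end{equation}

Next, $U$ is the generic fibre of the scheme
\[
\cl{U}={\rm Spec}\,\Z\Bigl[z_1,\ldots,z_k,
\prod_{0\le i<j\le k}(z_i-z_j)^{-1}\Bigr].
\]
There is a positive integer $t$ such that the inclusion of $U$ in $W$ extends,
over $\Z[1/t]$, to a morphism from $\cl{U}$ to the complement of the closure of
$D$ in our model of $W$.  If $p\notin S(\mathbf{z})$ then
$\mathbf{z}\in\cl{U}(\Z_p)$.  Provided that $p\nmid t$, such a prime does not
contribute to $N^{(1)}(\mathbf{z})$.  Thus
\begin{equation}\label{upperN}
N^{(1)}(\mathbf{z})\le\sum_{p\in S(\mathbf{z})}\log p+\log t.
\end{equation}
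The result follows on inserting~(\ref{lowerh}) and~(\ref{upperN}) into
Proposition~\ref{vojta}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{global}]
We apply Lemma~\ref{paths} with $k=m-2$ and $\eta=1/m$, and we put
\[
\Psi=\Phi\prod_{0\le i<j\le k}(z_i-z_j),\qquad E_m=1+\deg\Psi.
\]
Let $\cl{V}$ be an $X$-bounded set with more than $E_m$ elements, and fix
distinct vectors $u,w_0\in\cl{V}$.  The determinants are invariant under
${\rm SL}_2(\Z)$, so we may assume that $u=(1,0)$.  Every other member
$w=(x,y)$ of $\cl{V}$ then has $y=[u,w]$, whence $1\le|y|\le X$.  Writing
$w_0=(x_0,y_0)$ we define
\[
z(w)=\frac xy-\frac{x_0}{y_0}.
\]
No two members of $\cl{V}$ are proportional, so that $z$ takes more than
$\deg\Psi$ values on $\cl{V}\setminus\{u\}$.  A non-zero polynomial cannot
vanish throughout $T^k$ when $\#T$ exceeds its degree.  We can therefore find
$w_1,\ldots,w_k\in\cl{V}\setminus\{u\}$ such that the numbers $z_i=z(w_i)$
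satisfy $\Psi(\mathbf{z})\ne0$.  In particular the $m$ vectors
$u,w_0,\ldots,w_k$ are distinct, and~(\ref{pathineq}) holds.  We take these
vectors for $v_1,\ldots,v_m$, and estimate the three terms
in~(\ref{pathineq}) in turn.

If $w_i=(x_i,y_i)$ then
\begin{equation}\label{diff}
z_i-z_j=\frac{[w_i,w_j]}{y_iy_j}.
\end{equation}
Let $\Delta_\sigma$ be the cyclic product corresponding to the order
$u,w_{\sigma(0)},\ldots,w_{\sigma(k)}$, so that
\[
\Delta_\sigma=\pm\,y_{\sigma(0)}\,y_{\sigma(k)}
\prod_{i=1}^k[w_{\sigma(i)},w_{\sigma(i-1)}].
\]
Every cyclic product of our $m$ vectors is of this form.  It follows
from~(\ref{diff}) that
\[
L_\sigma(\mathbf{z})=\pm\,\Delta_\sigma\,(y_0\cdots y_k)^{-2}.
\]
The last factor does not depend on $\sigma$, and so the product formula shows
that
\begin{eqnarray*}
\sum_\nu\log\max_\sigma|L_\sigma(\mathbf{z})|_\nu^{-1}
&=&\sum_\nu\log\max_\sigma|\Delta_\sigma|_\nu^{-1}\\
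&=&\log\Lambda-\log\min_\sigma|\Delta_\sigma|\\
&\ge&\log\Lambda-m\log X.
\end{eqnarray*}

By~(\ref{diff}), any prime in $S(\mathbf{z})$ divides the determinant of two of
the $m$ vectors.  Those two vectors are adjacent in some cyclic order, so that
the prime divides $\Lambda$.  Hence
\[
\sum_{p\in S(\mathbf{z})}\log p\le\log\rad(\Lambda).
\]

Lastly, (\ref{diff}) shows that $|z_i|\le X$, and that the $z_i$ have the common
denominator $|y_0\cdots y_k|\le X^{k+1}$.  Thus $h(\mathbf{z})\le m\log X$, and
$\eta\,h(\mathbf{z})\le\log X$.

The inequality~(\ref{pathineq}) now becomes
\[
\log\Lambda-m\log X\le\log\rad(\Lambda)+\log X+c,
\]
in which $c$ depends only on $m$.  This proves the lemma, with $c_m=\exp(c)$.
\end{proof}

\appendix
\section*{Appendix}

We record here some lower bounds for the constants.  The constructions are of a
standard kind and do not use Proposition~\ref{vojta}.  They show in particular
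that the constant in Theorem~\ref{one} cannot be taken independent of $\ep$,
even when $\ell=1$.

\begin{prop}
Let $k$ be a positive integer.  If $k\ep<1$ then any constant admissible in
Theorem~\ref{one} satisfies $C(\ell,\ep)\ge\ell^k$, and when $k$ is even we also
have $C(1,\ep)\ge\binom{k}{k/2}$.  If $k\alpha<1$ then any constant admissible
in Theorem~\ref{two} satisfies $c(\alpha)\ge2^k$.
\end{prop}

For the first assertion let $P>\ell$ be large, and let $N$ be a product of $k$
distinct primes $p_j\in(P,2P]$.  We take
\[
R_{p_j}=\{aN/p_j:\,0\le a<\ell\}.
\]
The $\ell^k$ integers $x=\sum_ja_jN/p_j$ with $0\le a_j<\ell$ are distinct
modulo $N$, and each has $G(x)=N$.  They lie in $[0,X]$ with $X=k\ell N/P$.
Since $N^\ep\le(2P)^{k\ep}$ and $k\ep<1$, we have $XN^\ep\le N$ once $P$ is
large enough.

For the other two assertions let $s$ be large, and put
\[
N=\prod_{j=1}^k(1+js),\qquad d_J=\prod_{j\in J}(1+js)
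\quad\bigl(J\subseteq\{1,\ldots,k\}\bigr).
\]
The $d_J$ are distinct as polynomials in $s$.  For large $s$ they are therefore
$2^k$ distinct divisors of $N$, all congruent to $1$ modulo $s$.  Since
$N\le(k+1)^ks^k$, we have $s>N^\alpha$ if $k\alpha<1$ and $s$ is large.  This
gives the bound for $c(\alpha)$.

Finally, suppose that $k$ is even.  Choose $r$ with $sr\equiv-1\pmod N$, and
take $R_p=\{r\}$ for every $p\mid N$, so that $G(x)=\gcd(sx+1,N)$.  The integers
$x_J=(d_J-1)/s$ with $\#J=k/2$ lie in $[0,X]$, where
$X=(k+1)^{k/2}s^{k/2-1}$.  They satisfy
\[
G(x_J)=d_J\ge s^{k/2}\ge XN^\ep
\]
when $k\ep<1$ and $s$ is large, and there are $\binom{k}{k/2}$ of them.

\end{document}
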